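\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bt}{\mathbf t}
\newcommand{\E}{\mathcal E}

\title{Vortex membranes in four dimensions: finite-time collapse in every isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the binormal (or skew-mean-curvature) flow closed curves in $\R^3$ stay smooth forever, while certain products of spheres in $\R^5$ and higher collapse in finite time. We settle the remaining, scale-critical, case by constructing a smooth embedded torus in $\R^4$ that collapses. The singularity is a neck modelled on a complex conic, and we find the rate at which it shrinks.

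We then remove all restrictions on symmetry and topology: every closed oriented surface in $\R^4$ is isotopic to a $C^0$-close one that develops this singularity in an arbitrarily short time.
\end{abstract}

\tableofcontents

\section{Introduction}

The skew-mean-curvature flow moves a membrane $\Sigma^n\subset\R^{n+2}$ by its mean curvature vector turned through a right angle in the normal plane. For $n=1$ this is the vortex filament equation, whose smooth closed solutions are global, see e.g.\ \cite{JS}. Khesin and Yang \cite{KY} found that the product $\mathbb S^m\times\mathbb S^l$ with $0<m<l$ collapses in finite time, which gives singularities for all $n\ge3$. Their mechanism misses surfaces in $\R^4$, since the radii of a Clifford torus change only exponentially. This is also the dimension in which the Willmore energy is scale invariant.

Other work on the flow has established short-time well-posedness \cite{SoSu,So,HT} and global regularity for small perturbations of $\R^n$ with $n\ge3$ \cite{HLT,SZZ}. We know of no earlier example of a smooth closed surface in $\R^4$ with a finite life-span. (For the recent blow-up results on the Euler equation itself see \cite{BC} and its references. We make no claim about that equation.)

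Our first result is such an example: an embedded torus on which one circle shrinks to a point, see Theorem \ref{thm:torus}. Thus membranes can collapse exactly when $n\ge2$. Unlike the collapse of sphere products, this singularity is local. Our second result uses the locality to graft it onto an arbitrary surface, of any genus and knot type, see Theorem \ref{thm:main}.

\smallskip

Several ideas come from other equations. Lotay and Oliveira \cite{LO1,LO2} reduced circle-invariant mean curvature flow to a weighted flow of curves and found neckpinches with the same limit shape, the Lawlor neck; see also \cite{StSu}. Theorem \ref{thm:main} is similar in spirit to the theorem of Neves \cite{Ne} on Lagrangian mean curvature flow. Parabolic tools are not available here. Instead, Section \ref{sec:torus} combines modulation, higher-order energies and shooting, following the strategy of Merle, Rapha\"el and Rodnianski \cite{MRR} for Schr\"odinger maps. In Section \ref{sec:graft} we solve backwards from the singular time, as in \cite{Me,Pe}, and handle the loss of derivatives by an interpolation of Bona--Smith type \cite{BS}. Estimates of higher derivatives are collected in the Appendix.

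\section{Neckpinches in skew-mean-curvature flows}

\subsection{The binormal flow of surfaces}\label{sec:facts}

\begin{definition}
Let $\Sigma$ be a closed oriented surface. A smooth family of immersions $F_t:\Sigma\to\R^4$ is a \emph{skew-mean-curvature flow} if
\begin{equation}\label{eq:smcf}
\partial_tF=U:=-JH,
\end{equation}
where $H$ is the trace of the second fundamental form $A$, and $J$ is the positive rotation by $\pi/2$ in the normal planes.
\end{definition}

Let $\nabla$ and $\Delta$ be the normal connection and its Laplacian, and let $*$ denote contractions with parallel coefficients. In an orthonormal frame put
$$
h_{ij}=(A_{ij},U),\qquad \tilde A\xi=(A_{ij},\xi)A_{ij}.
$$
The metric changes at the rate $-2h$, the area form is preserved, and $J$ is parallel. A normal variation $\xi$ changes $H$, in the normal direction, by $\Delta\xi+\tilde A\xi$. Moreover,
\begin{equation}\label{eq:evol}
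\nabla_tH=-J\Delta H-\tilde AJH,\qquad
\nabla_t\nabla^kA=-J\Delta\nabla^kA+\sum_{i+j+l=k}\nabla^iA*\nabla^jA*\nabla^lA,
\end{equation}
see \cite{KY,SoSu,So}.

By \cite[Theorem 1.1]{So}, every smooth immersion generates a unique smooth solution. Its existence time is controlled by the area, $\|H\|_{L^{5/2}}$ and $\|A\|_{H^2}$, and on this time interval all norms $\|A\|_{H^k}$ are controlled by their initial values. Compactness and uniqueness then give continuous dependence on the data in $C^\infty$. Since $\frac d{dt}\|\nabla^kA\|_2^2\le C_k\|A\|_\infty^2\|\nabla^kA\|_2^2$ \cite[Section 2.3]{So}, a solution continues as long as $A$ is bounded. The same holds backwards in time, by reversing the orientation.

\subsection{Collapse in every isotopy class}

\begin{definition}
A solution on $[0,T)$ develops a \emph{neckpinch} of radius $r(t)\to0$ at $p\in\R^4$ if, up to reparametrization, there is a circle $c\subset\Sigma$ such that as $t\to T$:

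i) $F_t$ converges smoothly to an immersion on compact subsets of $\Sigma\setminus c$;

ii) the immersions $(F_t-p)/r(t)$, based at a point of $c$, converge in $C^2_{\rm loc}$, modulo rotations, to the conic $\{2zw=1\}\subset\C^2$;

iii) $\max|A|$ is comparable to $1/r(t)$.
\end{definition}

\begin{theorem}\label{thm:torus}
There is a smooth torus in $\R^4$ whose skew-mean-curvature flow is embedded and has bounded Willmore energy $\int|H|^2$ on a finite interval $[0,T)$, and develops a neckpinch of radius
\begin{equation}\label{eq:rate}
r(t)=\sqrt{T-t}\;\exp\Big(-(1+o(1))\sqrt{\tfrac12|\log(T-t)|}\Big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\Sigma\subset\R^4$ be any smooth closed oriented embedded surface, and let $p\in\Sigma$, $k\in\mathbb N$, $\varepsilon>0$. There is a smooth embedding $F_0:\Sigma\to\R^4$ such that:

{\rm i)} $F_0$ is isotopic to the inclusion, is $\varepsilon$-close to it in $C^0$, and is $\varepsilon$-close to it in $C^k$ outside the $\varepsilon$-ball around $p$;

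{\rm ii)} the flow of $F_0$ develops a neckpinch of radius \eqref{eq:rate} at $p$ at a time $T<\varepsilon$.
\end{theorem}

Together with global existence for curves and the examples $\mathbb S^1\times\mathbb S^{n-1}$, $n\ge3$, of \cite{KY}, either theorem gives the exact range of dimensions.

\begin{corollary}
There is a smooth closed membrane $\Sigma^n\subset\R^{n+2}$ whose binormal flow becomes singular in finite time if and only if $n\ge2$.
\end{corollary}

\begin{remark}
The singularity is of Type II: $(T-t)\max|A|^2\to\infty$. The law \eqref{eq:rate} is known from the Keller--Segel system \cite{HV,CGMN}. Our data are specially tuned, and we do not claim that the collapse is stable. The surfaces in Theorem \ref{thm:main} may cross themselves before time $T$, which does not affect the flow. We do not prove an analogue of that theorem for $n\ge3$.
\end{remark}

\subsection{Invariant tori and a weighted filament equation}

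Let the circle act on $\C^2$ by $(e^{i\theta}z,e^{-i\theta}w)$. Its orbits are the fibers of the Hopf map
$$
\Phi(z,w)=\big(\tfrac14(|z|^2-|w|^2),\ \tfrac12zw\big)\in\R\times\C=\R^3 .
$$
At distance $R$ from the origin $|\Phi|=R^2/4$, and $d\Phi$ is a homothety with factor $R/2$ on the orthogonal complement of the orbit. A closed curve $\gamma\subset\R^3\setminus0$ lifts to a torus. Let $s$ be the arc-length on $\gamma$, and put
$$
\bt=\gamma_s,\qquad f=|\gamma|,\qquad g=1/f .
$$

\begin{proposition}\label{prop:red}
For a suitable orientation of the tori $\Phi^{-1}(\gamma)$, the flow \eqref{eq:smcf} becomes
\begin{equation}\label{eq:curve}
\gamma_t=V:=f\,\bt\times\bt_s .
\end{equation}
On these tori $|H|=g^{1/2}|V|$, the operator norm of $h$ satisfies $|h|_{\rm op}\le\frac12g|V|$, and
$$
|A|\lesssim g^{1/2}+|H|,\qquad |\nabla A|\lesssim g+|H|^2+|V_s|,\qquad
|A||H|+|[J,\tilde A]|\lesssim g|V|+g|V|^2 .
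$$
\end{proposition}

\begin{proof}
The flow preserves equivariance by uniqueness, and an equivariant immersion of the torus avoids the origin. The area of the torus is $4\pi$ times the length of $\gamma$. Comparing first variations, we get $d\Phi(H)=f\bt_s$. This gives \eqref{eq:curve} and the formula for $|H|$.

Let $A^0$ be the second fundamental form of the lift of a tangent line of $\gamma$. The rotations commuting with the action induce all of $SO(3)$, so this lift is congruent to a complex curve $zw=\mathrm{const}$. In an orthonormal frame whose first vector is tangent to the orbit, we therefore have $A^0_{22}=-A^0_{11}$ and $A^0_{12}=\pm JA^0_{11}$. Hence $\tilde A^0$ is a scalar. Also $|A^0_{11}|\le1/R=\frac12g^{1/2}$, as the orbit is a circle of radius $R$.

The two lifts are tangent along the orbit, so $A-A^0$ has only the component $(A-A^0)_{22}=H$. Since $H\perp U$, the tensor $h=(A^0,U)$ has eigenvalues $\pm|A^0_{11}||H|$. This proves all the bounds but that for $\nabla A$. For the latter, differentiate the same decomposition: $A^0$, the frame and the linear map $V\mapsto H$ are smooth functions of $(F,\bt)$, homogeneous in $F$ of degrees $-1,0,-1$, and the unit derivative across the orbits is $f^{1/2}\partial_s$.
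\end{proof}

Until the end of Section \ref{sec:rate}, $J=\bt\times$ and $\nabla$ refer to the normal bundle of the curve. Equation \eqref{eq:curve} preserves the arc-length, and $\bt_t=V_s=\nabla_sV$. The curvature of the normal connection is
$$
[\nabla_t,\nabla_s]=\omega J,\qquad \omega=J\bt_s\cdot\bt_t=g\,V\cdot V_s .
$$
Put $P=\nabla_tV$, so that $V_t=P-(V\cdot V_s)\bt$. Differentiating $gV=J\bt_s$ once and twice in time, we obtain
\begin{align}
gP+g_tV&=J\nabla_s^2V,\label{eq:V}\\
g\nabla_tP+2g_tP+g_{tt}V&=J\nabla_s^2P-2\omega V_s-\omega_sV.\label{eq:P}
\end{align}

\section{Collapse of invariant tori}\label{sec:torus}

\subsection{Motivation: a line drifting into the origin}

The following heuristic is not used in the proofs. A line at distance $\lambda$ from the origin lifts to a conic with a waist of radius $2\sqrt\lambda$. To move towards the origin with a small speed $v$, the line must acquire the curvature $v/\sqrt{s^2+\lambda^2}$. This shape has time to spread over $|s|\lesssim\lambda/v$, where the tangent turns by about $v\log(1/v)$. As this region shrinks, it leaves behind the angle $v$ per unit of $\log(1/\lambda)$. This suggests $\log^2v\approx2\log(1/\lambda)$, a decay of the speed slow enough for $\lambda$ to vanish in finite time.

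\subsection{The collapse regime}

We consider curves, parametrized by $|s|\le s_*$ with the endpoints identified, for which $\gamma(-s)$ is the reflection of $\gamma(s)$ in the plane $\C=0\times\C$. The flow preserves this symmetry, which comes from $(z,w)\mapsto(w,z)$. We take $\bt(0)=e_1=(1,0)$. The tangent is constant in time at $s=0$ and $s=s_*$, so $V_s$ vanishes there.

Let $\Pi$ be the projection to $\C$. The position and the averaged velocity of the neck are
$$
a=\gamma(0,t)\in\C,\qquad b=\frac1N\int_\lambda^{e^N\lambda}\Pi V\,\frac{ds}s,\qquad
\text{where }\ \lambda=|a|,\quad \ell=\log\frac1\lambda,\quad N=\frac{\sqrt\ell}2 .
$$
Define also
$$
v=|b|,\qquad L=\log\frac1v,\qquad \mu=\frac v\lambda,\qquad b=-\mu e^{i\beta}a,\qquad
\rho=\sqrt{s^2+\lambda^2},\qquad y=\frac\rho\lambda,
$$
and two energies with their normalizations $X_1,X_2$:
$$
\E_1=\int|V_s|^2ds=v^2\mu\,X_1,\qquad \E_2=\int g|P|^2ds=v^2\mu^2X_2 .
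$$

Fix an even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Fix a symmetric embedded closed curve $\gamma_*$ with $\gamma_*(s)=se_1$ for $|s|\le2$, and $c_*>0$ with $|\gamma_*(s)|\ge4c_*|s|$. For a large $\ell_0$ put $\lambda_0=e^{-\ell_0}$, $v_0=e^{-\sqrt{2\ell_0}}$, $\mu_0=v_0/\lambda_0$. The \emph{initial curves} depend on $\alpha\in[-1,1]$. They are obtained from $\gamma_*$ by replacing its straight piece with the graph of $\chi(x)\varphi(x)$, where
$$
\varphi(0)=\lambda_0,\qquad\varphi'(0)=0,\qquad
\varphi''(x)=ie^{i\alpha}v_0\,\chi(\mu_0x)/\rho_0,\qquad \rho_0=\sqrt{x^2+\lambda_0^2}.
$$
From now on $\ell_0$ is sufficiently large, and implied constants do not depend on $\ell_0$ or $\alpha$.

We have $|\varphi'|\lesssim v_0\log(2\rho_0/\lambda_0)$. Thus the initial curves tend to $\gamma_*$ in $C^1$ as $\ell_0\to\infty$, and smoothly outside the piece $|x|\le1$ of the graph. On that piece
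$$
V=f\,\frac{(1,\varphi')\times(0,\varphi'')}{(1+|\varphi'|^2)^{3/2}}=\chi(\mu_0x)\big(-v_0e^{i\alpha}+E\big),\qquad
|\partial_x^jE|\lesssim v_0^2\rho_0^{-j}\log\frac{2\rho_0}{\lambda_0}\quad(j\le2).
$$
By \eqref{eq:V}, $\E_2\lesssim\int f|V_{ss}|^2+g^3|V|^4$. Since $v_0^2\mu_0\gg1$, integration gives
\begin{equation}\label{eq:init}
X_1+X_2\lesssim1,\qquad L^2=2\ell_0+o(1),\qquad\beta=\alpha+o(1)\qquad\text{at }t=0 .
\end{equation}

\begin{definition}
A solution is in the \emph{collapse regime} as long as
$$
X_1+X_2\le L^{1/2},\qquad \ell\le L^2\le4\ell,\qquad f\ge c_*\rho,\qquad|\beta|\le\tfrac12 .
$$
\end{definition}

The next four lemmas concern a solution that starts at an initial curve and has stayed in this regime. They show that it can leave only through $|\beta|=\frac12$. By \eqref{eq:mod} below $\ell$ increases, so $v\le e^{-\sqrt{\ell_0}}$ throughout. We write $\delta$ for any bound $Cv^\kappa$ with fixed $C,\kappa>0$. Such a bound absorbs powers of $L$ and $\ell$. Note that $f\asymp\lambda y$, $\int y^{-2}ds\lesssim\lambda$ and $\int y^{-1}ds\lesssim\lambda\ell$.

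\begin{lemma}
Let $\gamma^\perp=\gamma-(\gamma\cdot\bt)\bt$. Then
\begin{gather}
|V-b|\le\delta v+v\sqrt{X_1\mu|s|}\le\delta vy^{1/2},\qquad|\gamma^\perp-a|\lesssim v\lambda y^{3/2},\label{eq:p1}\\
g|V|\lesssim\mu,\qquad g|V|^2\lesssim v\mu,\qquad\int g^3|V|^4\lesssim v^2\mu^2,\qquad
\int f|\nabla_s^2V|^2\lesssim(1+X_2)v^2\mu^2,\label{eq:p2}\\
|V_s|\lesssim(1+X_1+X_2)^{1/2}\,v\mu\,(\mu\rho)^{-1/4}\le\delta\mu .\label{eq:p3}
\end{gather}
Furthermore, $|\dot b|\lesssim L^{-1/4}v\mu$ and
\begin{equation}\label{eq:mod}
\dot\ell=\mu\big(\cos\beta+O(\delta)\big),\qquad
\dot\mu=\mu^2\big(\cos\beta+O(L^{-1/4})\big),\qquad
\dot\beta=\mu\big(\sin\beta+O(L^{-1/4})\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $V(0)=\dot a$ and $|V(s)-\dot a|\le\sqrt{|s|\E_1}=v\sqrt{X_1\mu|s|}$. On the averaging interval $\mu s\le ve^N\le v^{1/2}$, so $|\dot a-b|\le\delta v$. Since $\mu|s|\le vy$, the first part of \eqref{eq:p1} follows. The second follows from $|\partial_s\gamma^\perp|\le f|\bt_s|=|V|$.

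The bound $|V|\le v+\delta vy^{1/2}$ gives the first three estimates in \eqref{eq:p2}. The fourth follows from \eqref{eq:V} and $|g_t|\le g^2|V|$. For \eqref{eq:p3} use
$$
|V_s(s)|^2\le2\int_{|s|}^{s_*}|V_s||\nabla_s^2V|\lesssim\rho^{-1/2}\,\E_1^{1/2}\Big(\int f|\nabla_s^2V|^2\Big)^{1/2}.
$$

Now differentiate $b=\int_0^1\Pi V(\lambda e^{N\sigma},t)\,d\sigma$. On the averaging interval $s|V_s|\le\delta v$ and $|V||V_s|\le\delta v\mu$, while $|\dot\ell|+|\dot N|\lesssim\mu$. Therefore
$$
|\dot b|\le\frac1N\int_\lambda^{e^N\lambda}|P|\frac{ds}s+\delta v\mu\lesssim\sqrt{\E_2/N}+\delta v\mu\lesssim L^{-1/4}v\mu .
$$
Together with $\dot a/a=-\mu(e^{i\beta}+O(\delta))$ this gives \eqref{eq:mod}.
\end{proof}

\subsection{Decay of the normalized energies}

The key fact is that the leading quadratic term in $\dot\E_2$ is negative when the neck moves towards the origin.

\begin{lemma}\label{lem:energy}
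One has $X_2\lesssim e^{-(\ell-\ell_0)}+\ell^{-1/8}$ and $X_1\lesssim e^{-(\ell-\ell_0)/2}+\ell^{-1/16}$.
\end{lemma}

\begin{proof}
Put $q(\xi)=g^3|\xi|^2-3g^5(\gamma\cdot\xi)^2$. Then
$$
-g_t=g^3\gamma\cdot V,\qquad -g_{tt}=g^3\gamma\cdot P+q(V)-g^3(\gamma\cdot\bt)(V\cdot V_s).
$$
Multiply \eqref{eq:P} by $P$ and integrate. The term $J\nabla_s^2P$ drops out, and $\frac12\dot\E_2=I_1+I_2+I_3$, where
\begin{gather*}
I_1=\int g^3\Big[\tfrac32(\gamma^\perp\cdot V)|P|^2+(\gamma^\perp\cdot P)(V\cdot P)\Big],\qquad
I_2=\int q(V)\,V\cdot P,\\
|I_3|\lesssim\int\big(g^2|V|^2|V_s|+g|V||V_s|^2+g|V|^2|\nabla_s^2V|\big)|P| .
\end{gather*}
By \eqref{eq:p2} and \eqref{eq:p3},
$$
|I_3|\lesssim\E_2^{1/2}\Big(\sqrt{v\mu}\;\mu\,\E_1^{1/2}+v\mu\,\|f^{1/2}\nabla_s^2V\|_2\Big)\le\delta v^2\mu^3 .
$$

In $I_1$ replace $(\gamma^\perp,V)$ by $(a,b)$. The bracket becomes at most $\lambda v|P|^2(1-\frac32\cos\beta)\le0$. By \eqref{eq:p1},
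$$
g^2\big(|\gamma^\perp-a||V|+\lambda|V-b|\big)\le\delta\mu,
$$
so the replacement costs at most $\delta\mu\E_2$. Hence $I_1\le\delta v^2\mu^3$.

In $I_2$ replace $q(V)$ by $q(b)$. Since $|q(V)-q(b)|\le\delta g^3v^2y$, this costs at most
$$
\delta\,\E_2^{1/2}\Big(\int g^5v^6y^3\Big)^{1/2}\le\delta v^2\mu^3 .
$$
What remains is almost a time derivative. Indeed, let $Q=\int q(b)(|V|^2-v^2)$. We have
$$
|q(b)|\lesssim g^3v^2,\qquad|\partial_tq(b)|\lesssim\mu g^3v^2,\qquad\big||V|^2-v^2\big|\le\delta v^2y .
$$
Thus $|Q|\le\delta v^2\mu^2$, $\int|q(b)|\lesssim\mu^2$, and
$$
\dot Q-2\int q(b)\,V\cdot P=-2v\dot v\int q(b)+O(\delta v^2\mu^3)=O(L^{-1/4}v^2\mu^3).
$$
Altogether $\frac d{dt}(\E_2-Q)\le CL^{-1/4}v^2\mu^3$. By \eqref{eq:mod}, $\frac d{d\ell}\log(v^2\mu^2)=2+O(L^{-1/4})$. Hence $\tilde X=(\E_2-Q)/(v^2\mu^2)=X_2+O(\delta)$ satisfies
$$
d\tilde X/d\ell\le-\tilde X+C\ell^{-1/8}.
$$
With \eqref{eq:init} this proves the first claim.

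Next, by \eqref{eq:V} and \eqref{eq:p2},
$$
\tfrac12\dot\E_1=\int-P\cdot\nabla_s^2V+\omega\,JV\cdot V_s=\int g_t\,P\cdot JV+\omega\,JV\cdot V_s
\le Cv\mu\big(\E_2^{1/2}+\E_1\big).
$$
Therefore $dX_1/d\ell\le-\frac34X_1+CX_2^{1/2}$, which proves the second claim.
\end{proof}

\subsection{The speed of the neck and the shape of the curve}\label{sec:rate}

For $|s|\le2/\mu$ we now have $|V|\lesssim v$, and so $\int_0^{|s|}|\bt_s|\lesssim vL$. Consequently,
\begin{equation}\label{eq:inner}
|\bt-e_1|\le\delta,\qquad f=(1+O(\delta))\rho\qquad\text{for }|s|\le2/\mu .
\end{equation}

\begin{lemma}\label{lem:L}
One has $L^2=2\ell+O(\ell^{31/32})$.
\end{lemma}

\begin{proof}
Consider the turning angle $\Theta=\int_0^{s_*}\chi(\mu s)\,\Pi\bt_s\,ds$. Since $\bt_s=gV\times\bt$, estimates \eqref{eq:p1} and \eqref{eq:inner} give, on the support of the cutoff,
$$
\rho\,\Pi\bt_s=-ib+O\big(\delta v+v\sqrt{X_1\mu s}\big).
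$$
Thus $\Theta=-ib\,(L+O(1))$. Using $\bt_{st}=V_{ss}$ and $V_s(0)=0$, we also find
$$
\dot\Theta=\frac{\dot\mu}\mu\int_0^{s_*}\mu s\,\chi'(\mu s)\,\Pi\bt_s\,ds-\mu\int_0^{s_*}\chi'(\mu s)\,\Pi V_s\,ds
=ib\,\frac{\dot\mu}\mu+O\big(v\mu(X_1^{1/2}+\delta)\big).
$$
Hence $\tilde L=-\log|\Theta|=L+O(\log L)$ satisfies
$$
\frac{d\tilde L^2}{d\ell}=2+O\big(X_1^{1/2}+L^{-1/4}\big)=2+O\big(e^{-(\ell-\ell_0)/4}+\ell^{-1/32}\big).
$$
Integrate and use \eqref{eq:init}.
\end{proof}

\begin{lemma}\label{lem:shape}
As $\ell_0\to\infty$, $|\bt(s,t)-\bt(s,0)|\to0$ uniformly in $s$, $t$, $\alpha$. In particular, the curves are embedded and $f\ge2c_*\rho$.
\end{lemma}

\begin{proof}
The function $\mu$ increases. As long as $\mu|s|\le1$ the claim follows from \eqref{eq:inner}. By \eqref{eq:p3}, \eqref{eq:mod} and Lemma \ref{lem:energy}, the later change of $\bt(s,\cdot)$ is at most
$$
\int|V_s|\,dt\lesssim e^{-\sqrt{\ell_0}}\int_{1/|s|}^\infty(\mu|s|)^{-1/4}\frac{d\mu}\mu\lesssim e^{-\sqrt{\ell_0}} .
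$$
So $\gamma$ is $C^1$-close to $\gamma_*$, and $\gamma=a+\gamma_*(s)+o(1)|s|$. As $|a+se_1|=\rho$, the bound on $f$ follows.
\end{proof}

\subsection{Aiming at the origin}

Write $\tau=T-t$. The following bounds are those needed to estimate higher derivatives.

\begin{definition}\label{def:contr}
A family of surfaces on a subinterval of $[T-1,T)$ is \emph{controlled}, with a constant $K$, if its area is at most $K$ and
$$
|A|\le\tau^{-3/5},\qquad|\nabla A|\le\tau^{-6/5},\qquad|h|_{\rm op}\le\frac4{5\tau},\qquad
|A||H|+|[J,\tilde A]|\le\frac K\tau .
$$
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Fix a large $\ell_0$. By \eqref{eq:init} there is an interval of parameters $\alpha$ on which $|\beta(0)|\le\frac12$, with the values $-\frac12$ and $\frac12$ at its ends. By Lemmas \ref{lem:energy}--\ref{lem:shape}, a solution can leave the collapse regime only when $\beta=\pm\frac12$, and then $\pm\dot\beta>0$ by \eqref{eq:mod}. The two sets of parameters leaving through the two sides are therefore open, disjoint and nonempty. Some parameter belongs to neither of them.

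The corresponding solution $F^*$ stays in the regime on its maximal interval $[0,T)$, and is embedded there. Since $\frac d{dt}\mu^{-1}\le-\frac34$, the time $T$ is finite. By Proposition \ref{prop:red}, \eqref{eq:p2} and \eqref{eq:p3},
\begin{equation}\label{eq:A}
|A|\lesssim\lambda^{-1/2},\qquad|\nabla A|\lesssim\lambda^{-1}.
\end{equation}
So the decreasing function $\lambda$ tends to $0$, for otherwise the flow would continue. Then $\beta\to0$, since by \eqref{eq:mod} any other behavior drives $|\beta|$ to $\frac12$. As $\mu=e^{\ell-L}\to\infty$, we get $\mu\tau\to1$. Now $\lambda=e^{-L}/\mu$ and Lemma \ref{lem:L} give \eqref{eq:rate} for $r=2\sqrt\lambda$.

Since $\lambda|\bt_s|\lesssim v\to0$, the curves $\gamma/\lambda$ converge in $C^2_{\rm loc}$, modulo rotations about $e_1$, to the line $\R\times\{1\}$. With \eqref{eq:A} this gives properties ii) and iii) of a neckpinch at the origin, for the circle $c=\{s=0\}$.

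The Willmore energy is $\mathcal W=4\pi\int g|V|^2$, and \eqref{eq:V} gives $\dot{\mathcal W}=-4\pi\int g_t|V|^2$. By \eqref{eq:p1}, $|V|\lesssim v$ for $\mu|s|\le1$, and $g|V|\lesssim v\mu$ for $\mu|s|\ge1$. Hence $|\dot{\mathcal W}|\lesssim v\mu(1+\mathcal W)$. So $\mathcal W$ is bounded, because
\begin{equation}\label{eq:int}
\int_0^Tv\mu\,dt\lesssim\int_{\ell_0}^\infty e^{-\sqrt\ell}\,d\ell<\infty .
\end{equation}

Finally, \eqref{eq:p1} and \eqref{eq:inner} give $g|V|\le(1+\delta)\mu$, so $|h|_{\rm op}\le(\frac12+o(1))/\tau$. Also $\lambda=\tau^{1+o(1)}$. By Proposition \ref{prop:red} and \eqref{eq:A}, $F^*$ is controlled near $T$, with room to spare in every inequality. Property i) is deduced from this in Lemma \ref{lem:away} of the Appendix.
\end{proof}

\section{Grafting the neck onto an arbitrary membrane}\label{sec:graft}

The flow has infinite speed of propagation, so solutions cannot simply be cut and pasted. Moreover, the potential $\tilde A$ in the linearized equation has size $r^{-2}\gg1/\tau$. However, only the commutator $[J,\tilde A]=O(1/\tau)$ affects the $L^2$ norm of a perturbation. Perturbations therefore grow at most polynomially, with or without symmetry.

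We write $O(\tau^\infty)$ for a quantity that is $O(\tau^j)$ for every $j$. Norms are taken in the induced metrics.

\begin{proposition}\label{prop:graft}
Let $s_1>0$ be small, and let $\Sigma$ be a closed oriented surface containing a copy of the annulus $\{|s|<2s_1\}$ of the torus above. Let $G_T:\Sigma\setminus c\to\R^4$ be any smooth immersion that equals $F_T^*$ on this annulus. Then there is a solution of \eqref{eq:smcf} on some interval $[t_0,T)$ which, up to reparametrization, differs in every $C^k$ norm by $O(\tau^\infty)$ from $F^*_t$ on $\{|s|\le s_1\}$, and by $O(\tau)$ from $G_T$ elsewhere.
\end{proposition}

\begin{proof}
\emph{Step 1: an approximate solution.} Equation \eqref{eq:smcf} determines from $G_T$, by local formulas, a formal Taylor series in $t-T$ on $\Sigma\setminus c$. On the annulus it is the Taylor series of $F^*$, by Lemma \ref{lem:away}. Use Borel's lemma to realize it by a smooth family $\tilde G$ outside $\{|s|<s_1/2\}$, and put
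$$
G=\chi(s/s_1)F^*+(1-\chi(s/s_1))\tilde G .
$$
The error $\mathcal R=\partial_tG+JH(G)$ vanishes near $c$ and is $O(\tau^\infty)$. Near $T$ the family $G$ is controlled with room to spare, and $|\nabla^kA|\le C_k\tau^{-C_k}$ for all $k$ by Lemma \ref{lem:high}.

Call a surface \emph{close} at time $t$ if it is a normal graph $G_t+\phi$ with $\|\phi\|_{C^6}\le\tau^M$. The immersion $G_t$ is covered by graph charts of size $\tau^C$, in which any fixed number of derivatives is bounded by a power of $1/\tau$. Hence, for a large fixed $M$ and small $\tau$, close surfaces are controlled with a common constant. Also, by the implicit function theorem, one close surface $G_t+\phi'$ is a normal graph $\psi$ over any other, $G_t+\phi$, with
$$
\|\psi\|_{C^4}\le\tau^{M/2},\qquad\|\phi-\phi'\|_\infty\lesssim\|\psi\|_\infty .
$$

\emph{Step 2: comparison in $L^2$.} Let $F$ be a close solution. Let $F+\psi$ be a close family whose normal velocity satisfies \eqref{eq:smcf} up to an error $\mathcal R'$. Project its equation to the normal bundle of $F$. The first variation of the normal projection exchanges tangent and normal vectors, so it does not contribute to the linear part. We obtain
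$$
\nabla_t\psi=-J(\Delta\psi+\tilde A\psi)+\mathcal N+O(|\mathcal R'|),\qquad
|\mathcal N|\le\tau^{-C}\big(|\psi|+|\nabla\psi|+|\nabla^2\psi|\big)^2,
$$
with $C$ independent of $M$. Apply the Gagliardo--Nirenberg inequality $\|\psi\|_{W^{2,4}}^2\lesssim\|\psi\|_{L^2}\|\psi\|_{C^4}$ in each chart. It gives $\|\mathcal N\|_2\le\tau^{M/2-C'}\|\psi\|_2\le\|\psi\|_2$ once $M$ is large. The operator $J\Delta$ is skew-adjoint, and $(J\tilde A\psi,\psi)=\frac12([J,\tilde A]\psi,\psi)$. Therefore
\begin{equation}\label{eq:L2}
\Big|\frac d{dt}\|\psi\|_2\Big|\le\frac C\tau\|\psi\|_2+C\|\mathcal R'\|_\infty .
\end{equation}

\emph{Step 3: solving backwards.} Let $\tau_n=2^{-n}$ and $t_n=T-\tau_n$. Fix a large $n_0$ and put $t_0:=t_{n_0}$. For $n\ge n_0$ let $F^n$ be the solution that equals $G$ at $t_n$, run backwards. While it is close, denote its graph function by $\phi_n$, and set $\phi_n=0$ for $t\ge t_n$. We prove by induction that $F^n$ exists and is close on $[t_0,t_n]$, and that
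\begin{equation}\label{eq:tel}
\sup_t\|\phi_{n+1}-\phi_n\|_{C^k}\le C_{k,j}\,\tau_n^j\qquad\text{for all }k,j,
\end{equation}
with constants independent of $n$ and $n_0$.

There is nothing to prove for $F^{n_0}$. Suppose that $F^n$ is close on $[t_0,t_n]$, and consider an interval $[t',t_{n+1}]$, $t'\ge t_0$, on which $F^{n+1}$ is close. Apply \eqref{eq:L2} to $F=F^{n+1}$ and to the family $G+\phi_n$. Here $\psi(t_{n+1})=0$, and the error is $O(\tau_n^\infty)$ and vanishes for $t<t_n$. Gronwall's inequality loses only a fixed power of $\tau_n$, so $\|\psi\|_2=O(\tau_n^\infty)$. As $|\nabla\psi|\le1$, the same holds for $\|\psi\|_\infty$, and hence for $\|\phi_{n+1}-\phi_n\|_\infty$.

On the other hand, Lemma \ref{lem:high}, applied backwards from $t_n$ and $t_{n+1}$, gives $|\nabla^kA|\le C_k\tau_n^{-C_k}$ for both solutions. So each $C^k$ norm of $\phi_n$ and $\phi_{n+1}$ is bounded by a power of $1/\tau_n$. Interpolation now gives \eqref{eq:tel} for $t\ge t'$.

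At time $t$ only the differences with $\tau_{n+1}<\tau$ are nonzero. Summing them, we get
\begin{equation}\label{eq:flat}
\|\phi_{n+1}(t)\|_{C^k}\le C'_{k,j}\,\tau^j .
\end{equation}
For $k=6$, $j=M+1$ and $n_0$ large this is at most $\frac12\tau^M$. By continuity and the continuation criterion of Section \ref{sec:facts}, we can thus take $t'=t_0$. This completes the induction.

By \eqref{eq:tel} the $\phi_n$ converge with all space derivatives, and by their equation also with all time derivatives on $[t_0,T)$. The limit $\phi$ obeys \eqref{eq:flat}, and $G+\phi$ has normal velocity $-JH$. A reparametrization removes the tangential velocity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a small isotopy supported near $p$, the surface meets a ball $B$ around $p$, of radius much less than $\varepsilon$, in a flat disc. After a rigid motion, $p=0$ and the disc lies in $\{w=0\}$, oriented as in Proposition \ref{prop:red}. It is the lift of the radius of the ball $\Phi(B)$ in the direction $e_1$.

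Let $\gamma$ be the curve of $F^*$. By Lemma \ref{lem:shape} we may assume $|\bt-e_1|\le\frac1{10}$ for $|s|\le1$. Choose a sequence of times tending to $T$ along which $a/|a|$ converges to some $\nu\in\C$.

For a small $s_1$ replace the radius by the following arc $\Gamma\subset\Phi(B)$. It leaves the origin along a segment in the direction $-\nu$, turns around, follows $\gamma(s,T)$ for $|s|\le2s_1$, and ends along the original radius. We choose it without self-intersections, apart from its second passage through the origin at $s=0$. The initial segment lifts to a flat disc, so the lift of $\Gamma$ is a disc in which the circle $c$ is sent to the origin. Together with $\Sigma\setminus B$ it defines a map $G_T$ as in Proposition \ref{prop:graft}.

The resulting solution $F_t$ develops a neckpinch of radius \eqref{eq:rate}. For $t$ near $T$ it has the required closeness to $\Sigma$. It remains to show that, at late times of our sequence, $F_t$ is an embedding isotopic to the inclusion. Any such time can then serve as the initial one.

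Consider $\hat F_t=\chi(s/s_1)F_t^*+(1-\chi(s/s_1))G_T$. Inside $B$ it is the lift of an arc $\Gamma_t$, which equals $\gamma(\cdot,t)$ for $|s|\le s_1$ and converges smoothly to $\Gamma$ elsewhere. At late times of the sequence,
$$
\gamma\cdot\nu\ge\tfrac12\lambda-\tfrac1{10}|s|,\qquad|\gamma|\ge\tfrac9{10}\rho\qquad(|s|\le s_1).
$$
So this piece makes an angle of at least $\pi/4$ with the initial segment, and $\Gamma_t$ is embedded. By the light bulb trick, all embedded arcs joining the two boundary spheres of $\mathbb S^2\times[0,1]$ are isotopic. Hence $\Gamma_t$ is isotopic to the radius through arcs that are straight near the origin and fixed near the outer end. Lifting, we see that $\hat F_t$ is an embedding isotopic to the inclusion.

The curvature of $\hat F_t$ is $O(1/r)$. Moreover, points at intrinsic distance $\gtrsim r$ are at distance $\gtrsim r$ in $\R^4$. For the neck and the flat disc through the origin this follows from the angle bound and the homogeneity of $\Phi$. For two points of the neck it holds because chords and arcs of $\gamma$ are comparable. For other pairs it follows from the choice of $\Gamma$. Since $\|F_t-\hat F_t\|_{C^1}=O(\tau)=o(r)$, the segment from $\hat F_t$ to $F_t$ consists of embeddings.
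\end{proof}

\section{Appendix: Higher derivatives of the curvature}

Put $Y_k=\|\nabla^kA\|_2$. We use Hamilton's inequalities for a tensor $B$ on a closed surface \cite[Section 12]{Ha}, whose constants do not depend on the metric or the connection:
$$
\|\nabla^jB\|_{2k/j}\le C_k\|B\|_\infty^{1-j/k}\|\nabla^kB\|_2^{j/k},\qquad
\|\nabla^jB\|_2\le C_k\|B\|_2^{1-j/k}\|\nabla^kB\|_2^{j/k}.
$$

\subsection{Polynomial bounds for controlled solutions}

\begin{lemma}\label{lem:high}
Let a solution of \eqref{eq:smcf} be controlled on $[T-\tau',T-\tau'']$, and let $k=2m\ge2$. Then the values of $Y_k+\tau^{-4k/5-1}$ at the two endpoints differ by a factor of at most $C_k(\tau'/\tau'')^{4k/5+C_0}$. Here $C_k$ depends only on $k$ and $K$, while $C_0$ depends only on $K$.
\end{lemma}

A controlled surface is a graph on the scale $\tau^{3/5}$. So, by the Sobolev inequality, polynomial bounds for all $Y_k$ imply pointwise polynomial bounds for all $\nabla^kA$.

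\begin{proof}
Let $\Lambda=\tau^{-3/5}$, $W=\Delta^{m-1}H$, $Z=\|\Delta W\|_2$ and $S=\Lambda Y_{k-1}+\Lambda^2Y_{k-2}$. By the Gauss, Ricci and Codazzi equations, $\nabla^kA$ is symmetric in all indices up to terms cubic in $A$ with $k-2$ derivatives. Integration by parts and Hamilton's first inequality therefore give
\begin{equation}\label{eq:ell}
Y_k^2=Z^2+O_k(S^2),\qquad\|\nabla^2W\|_2^2=Z^2+O_k(S^2).
\end{equation}
For a normal field $\xi$,
$$
[\nabla_t,\Delta]\xi=2h_{ij}\nabla_i\nabla_j\xi+(\nabla A*A)*\nabla\xi+(A*\nabla^2H+\nabla A*\nabla A)*\xi .
$$
Substitute this and \eqref{eq:evol} into
$$
\nabla_t\Delta^mH=\Delta^m\nabla_tH+\sum_{l=0}^{m-1}\Delta^{m-1-l}[\nabla_t,\Delta]\Delta^lH .
$$
Apart from $-J\Delta^{m+1}H$, all terms are cubic in $A$ with $k$ derivatives. If at least two factors are differentiated, then Hamilton's first inequality for $B=\nabla A$ bounds the term in $L^2$ by $C_k\Lambda^2S$. The errors from permuting indices in the remaining terms obey the same bound. Up to such errors,
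$$
\nabla_t\Delta W=-J\Delta^2W-\tilde AJ\Delta W+k\,h_{ij}\nabla_i\nabla_jW+A*H*\nabla^2W .
$$
The coefficients of the last term do not depend on $k$, since it comes only from $(\Delta^m\tilde A)JH$ and from the summand $l=0$.

The tensor $h$ is traceless. In its eigenframe
$$
|h_{ij}\nabla_i\nabla_jW|^2=|h|_{\rm op}^2\,|\nabla_1\nabla_1W-\nabla_2\nabla_2W|^2\le|h|_{\rm op}^2\big(2|\nabla^2W|^2-|\Delta W|^2\big).
$$
Pair the evolution equation with $\Delta W$, and use \eqref{eq:ell} and Definition \ref{def:contr}. This gives
$$
\tau|\dot Z|\le(4k/5+C)Z+C_k\tau\Lambda^2S .
$$
We have $Y_0\lesssim\tau^{-1}$. By Hamilton's second inequality, for every $\eta>0$,
$$
S\le\tau\Lambda^2S\le\tau^{-4/5}Y_{k-1}+\tau^{-8/5}Y_{k-2}\le\eta Y_k+C_{k,\eta}\,\tau^{-4k/5-1}.
$$
Take $\eta$ small, depending on $k$. Then, for a large $C_k$, the quantity $\hat Z=Z+C_k\tau^{-4k/5-1}$ is comparable to $Y_k+\tau^{-4k/5-1}$ and satisfies $\tau|d\hat Z/dt|\le(4k/5+C_0)\hat Z$.
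\end{proof}

\subsection{Smoothness away from the neck}

In Lemma \ref{lem:high} each derivative costs $\tau^{-4/5}$. Away from the neck one derivative can be traded for a full power of $\tau$, and this removes the growth altogether.

\begin{lemma}\label{lem:away}
Outside the circle $c$, the solution $F^*$ extends to $t=T$ as a smooth family of immersions.
\end{lemma}

\begin{proof}
Let $\zeta=\zeta(s)\in[0,1]$ be a cutoff vanishing near $s=0$, and let $D$ be its support on the torus. Then $|\nabla\zeta|$ is bounded. We use the localized interpolation inequality of Kuwert and Sch\"atzle \cite[Corollary 5.5]{KS}: for $i+j+l=k\ge1$,
$$
\Big|\int\zeta^{2k}\,\nabla^iA*\nabla^jA*\nabla^lA*\nabla^kA\Big|\le C\sup_D|A|^2\Big(\int\zeta^{2k}|\nabla^kA|^2+\int|A|^2\Big),
$$
where $C$ depends on $k$ and $\sup|\nabla\zeta|$. By the Gauss--Bonnet theorem $\int|A|^2=\mathcal W$, which is bounded. By Proposition \ref{prop:red} and \eqref{eq:p2}, $\sup_D|A|^2\le C(1+v\mu)$. Hence \eqref{eq:evol} shows that $u=(1+\int\zeta^{2k}|\nabla^kA|^2)^{1/2}$ satisfies
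\begin{equation}\label{eq:loc}
\dot u\le C(1+v\mu)\,u+C\|\nabla^{k+1}A\|_{L^2(D)} .
\end{equation}
The coefficient of $u$ is integrable by \eqref{eq:int}.

Let $p_k$ be the infimum of those $p\ge0$ for which $\|\nabla^kA\|_{L^2(D)}=O(\tau^{-p})$ for every such $D$. Lemma \ref{lem:high} gives $p_k\le4k/5+C_0$ for even $k$, while \eqref{eq:loc} gives $p_k\le\max(p_{k+1}-1,0)$. Thus $p_k\le\max(p_{k+j}-j,0)$, which is $0$ for large $j$ with $k+j$ even.

The last term of \eqref{eq:loc} is therefore integrable, and every $\nabla^kA$ is bounded in $L^2(D)$. Since $|\nabla^kA|$ depends only on $s$, the one-dimensional Sobolev inequality makes these bounds pointwise. Integrating the evolution of the metric and the connection in time, we find that the metrics on $D$ remain equivalent and that all derivatives of $F^*$ stay bounded up to $T$.
\end{proof}

\end{document}
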